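# Sharp volume growth under positive intermediate curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal asymptotic constant and the optimal limiting exponential rate in the volume growth estimates for manifolds with positive $m$-intermediate curvature and a Ricci lower bound. In particular, $\mathrm{Ric}\ge0$ and $\mathrm{Scal}\ge2$ imply $\limsup_{R\to\infty}\operatorname{vol}B_R/R^{n-2}\le4\pi\omega_{n-2}$ in every dimension. This is the value for $\mathbb R^{n-2}\times S^2$.

## 1. Introduction

Throughout, $(M^n,g)$ is complete and connected, and
$$2\le m\le n-1,\qquad d=m-1,\qquad q=n-m+1 .$$
We write $V(x,R)=\operatorname{vol}B(x,R)$, $\omega_d$ for the volume of the unit ball in $\mathbb R^d$, and $|S^q|$ for the volume of the unit $q$-sphere. The intermediate curvature [BHJ] of the plane spanned by the first $m$ vectors of an orthonormal basis is
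$$\mathcal C_m=\sum_{a\le m}\sum_{b>a}\sec(e_a,e_b).$$
Thus $\mathcal C_2$ is the bi-Ricci curvature and $2\mathcal C_{n-1}=\mathrm{Scal}$. The model $\mathbb R^d\times S^q$ has $\mathrm{Ric}\ge0$ and $\mathcal C_m\ge q-1$.

### Known results

Koirala [K] proved that $\mathrm{Ric}\ge-k$ and $\mathcal C_m\ge\kappa>0$ imply
$$V(x,R)\le C\kappa^{-q/2}R^{d}\,e^{C_n\sqrt k\,R}.\tag{1.1}$$
Antonelli [A] independently obtained this for small $kR^2$. The case $k=0$, $m=n-1$ answers a question of Gromov, and was also proved by Ge [Ge] and Kong–Zhu [KZ]. Qin [Q] weakened the scalar curvature hypothesis. None of these works identifies the optimal constant. The exponential factor in (1.1) comes from Bishop–Gromov comparison, whose rate is $\sqrt{(n-1)k}$.

To my knowledge, the sharp constant was known only for $m=2$, apart from Bishop's theorem for $m=1$. It is due to Wei–Xu–Zhang [WXZ] for $n=3$, Antonelli–Xu [AX] for $n\le5$ under noncollapsing, Zhou–Zhu [ZZ] for $n\le7$, and J. Zhu [Z] for all $n$. The last two papers treat all radii. Both [A] and [Z] record that the optimal constant is open in general.

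### New results

**Theorem A (sharp constant).** *If $\mathrm{Ric}\ge0$ and $\mathcal C_m\ge q-1$, then for every $o\in M$,*
$$\limsup_{R\to\infty}\frac{V(o,R)}{\omega_dR^d}\le|S^q| .$$

Equality holds for $\mathbb R^d\times S^q$. The theorem is new for every $m\ge3$, and in particular for scalar curvature in all dimensions $n\ge4$. For $m\ge4$, equality also holds for some metrics with $\mathrm{Ric}>0$, so there is no rigidity (Section 7).

**Theorem B (sharp exponential rate).** *For every $\varepsilon>0$ there are $\delta,A>0$, depending only on $n$ and $\varepsilon$, with the following property. If $\mathrm{Ric}\ge-k$, $\mathcal C_m\ge\kappa>0$ and $0\le k\le\delta\kappa$, then for all $x$ and $R$,*
$$V(x,R)\le A\,\kappa^{-q/2}R^{d}\exp\big((\sqrt{m-2}+\varepsilon)\sqrt k\,R\big).$$

The number $\sqrt{m-2}$ cannot be lowered. For $m\ge3$ it is attained by the product of a small $q$-sphere with the hyperbolic $d$-space of Ricci curvature $-k$ [K, Remark 1.2].

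The proof of Theorem A uses two further new results.

**Theorem C (the splitting factor).** *Suppose $\mathrm{Ric}_{M_i}\ge-k_i$ with $k_i\to0$, $\mathcal C_m\ge\kappa>0$, and $(M_i^n,x_i)$ with normalized volume converges to $\mathbb R^d\times Y$. Then $Y$ is a point or an $\mathrm{RCD}(\kappa,q)$ space. In particular $\operatorname{diam}Y\le\pi\sqrt{(q-1)/\kappa}$.*

B. Zhu and X. Zhu [ZhZh] proved the noncollapsed case for $n=3$. Non-sharp diameter bounds appear in [WXZZ] and [A], and [A] notes that the optimal one was unknown.

**Theorem D (sharp entropy bound).** *For every $\varepsilon>0$ there is $\delta(n,\varepsilon)>0$ with the following property. If $\mathrm{Ric}\ge-k$, $\mathcal C_m\ge q-1$, $t\ge1/\delta$ and $kt\le\delta$, then the heat kernel satisfies, for every $x$,*
$$-\int K(x,y,t)\log K(x,y,t)\,dy\le\log\big(|S^q|(4\pi et)^{d/2}\big)+\varepsilon .$$

Theorem A is asymptotic. I do not prove the sharp bound at every finite radius.

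## 2. Tools

The letter $C$ denotes constants depending only on $n$, and subscripts show further dependence. Distance is written $|xy|$, and $\operatorname{av}_Bf$ is the average of $f$ over $B$. We use the standard cutoffs with bounded gradient and Laplacian available under a Ricci lower bound [CC1].

**Heat kernel.** If $\mathrm{Ric}\ge-k$, then [LY]
$$C^{-1}e^{-Ckt-|xy|^2/3t}\le V(x,\sqrt t)K(x,y,t)\le Ce^{Ckt-|xy|^2/5t}.\tag{2.1}$$
If $\mathrm{Ric}\ge0$, then for $s<t$,
$$\Delta\log K(x,\cdot,t)\ge-\frac n{2t},\qquad K(z,y,s)\le\Big(\frac ts\Big)^{n/2}e^{\frac{|zz'|^2}{4(t-s)}}K(z',y,t).\tag{2.2}$$
Also for $\mathrm{Ric}\ge0$, Hamilton's estimate [Ko] for the heat semigroup $P_t$ and bounded $w>0$ gives
$$t|\nabla\log P_tw|^2\le\log\frac{\sup w}{P_tw},\qquad t|\nabla_y\log K(x,y,t)|^2\le C\Big(1+\frac{|xy|^2}t\Big).\tag{2.3}$$

**Fisher metric.** Put
$$S(x,t)=-\int K\log K\,dy,\qquad G_t(x)=2t\int d_x\log K\otimes d_x\log K\;K\,dy .$$
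Let $\lambda_t$ be the $m$-th largest eigenvalue of $G_t$. If $\mathrm{Ric}\ge-k$, $\mathcal C_m\ge\kappa$ and $kt\le1$, then [K, Section 2 and Theorem 3.1]
$$0\le G_t\le(1+Ckt)g,\qquad(\partial_t-\Delta)S=\frac{\operatorname{tr}G_t}{2t},\qquad P_t\lambda_t\le C(\kappa t)^{-1/m}.\tag{2.4}$$
Set $\mathcal N=S-\frac d2\log(4\pi et)$. By (2.1),
$$\big|\mathcal N(x,t)-\log\big(t^{-d/2}V(x,\sqrt t)\big)\big|\le C\qquad(kt\le1).\tag{2.5}$$

**Convergence.** All limits are pointed measured Gromov–Hausdorff limits. If $k_i\to0$, they are $\mathrm{RCD}(0,n)$ spaces. We use four standard facts.

* **(F1)** Heat kernels converge [AHT]. Hence, by (2.1), so do entropies.
* **(F2)** At almost every point of a limit, all tangent cones are one Euclidean space, with a multiple of Lebesgue measure [CC2, Gi].
* **(F3)** If $f_i\to f$ locally uniformly and $\Delta f_i$ is locally uniformly bounded, then $f_i\to f$ strongly in $H^{1,2}_{\rm loc}$. Inner products of gradients of strongly convergent sequences converge in $L^1_{\rm loc}$. Their integrals still converge when one sequence converges only weakly. A compactly supported Lipschitz function $\varphi\ge0$ is a strong $H^{1,2}$ limit of equi-Lipschitz functions $\varphi_i\ge0$ with uniformly bounded supports [AH].
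* **(F4)** If $k_i\to0$ and $(M_i,x_i)\to\mathbb R^d\times Y$, there are $L_i\to\infty$ and harmonic maps $u_i:B(x_i,L_i)\to\mathbb R^d$ converging to the projection such that, for each $L$,
$$\sup_{B(x_i,L)}|\nabla u_i^a|\le1+o(1),\qquad \operatorname{av}_{B(x_i,L)}\sum_{a,b}\big(|\langle\nabla u^a_i,\nabla u^b_i\rangle-\delta_{ab}|+|\nabla^2u_i^a|^2\big)\to0 .$$
Conversely, given harmonic maps with these bounds and $u_i(x_i)=0$, a subsequence converges to some $\mathbb R^d\times Y$, with $u_i$ converging to the projection [CC1, CN, KW].

Finally, integration by parts and Young's inequality give, for compactly supported $\eta\ge0$,
$$\int\eta e^f|\nabla f|^4\le C\int\eta e^f|\nabla^2f|^2+2\int|\nabla\eta|e^f|\nabla f|^3 .\tag{2.6}$$

## 3. Proof of Theorem C

The next lemma refines the Weitzenböck arguments of [A, K]. Every error term contains the Hessian of one of the first $d$ functions.

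**Lemma 3.1.** *Assume $\mathcal C_m\ge\kappa$. Let $\varphi\ge0$ be Lipschitz with compact support, and let $f_1,\dots,f_m$ be smooth with $|\nabla f_a|\le A$ on $\operatorname{supp}\varphi$. Let $\Gamma=(\langle\nabla f_a,\nabla f_b\rangle)$, with cofactors $\Gamma^{ab}$. Then*
$$\kappa\int\varphi\det\Gamma\le\int\varphi\sum_{a,b}\Gamma^{ab}\mathrm{Ric}(\nabla f_a,\nabla f_b)+C_A\int\sum_{a\le d}|\nabla^2f_a|\Big(|\nabla\varphi|+\varphi\sum_{b\le m}|\nabla^2f_b|\Big).$$

*Proof.* For an $m$-plane $E$ we have $\mathcal C_m(E)=\operatorname{tr}_E\mathrm{Ric}-\operatorname{tr}_{\Lambda^2E}\mathrm{Rm}$. So for independent vectors $\xi_1,\dots,\xi_m$ with Gram matrix $\Gamma$,
$$\kappa\det\Gamma\le\sum_{a,b}\Gamma^{ab}\mathrm{Ric}(\xi_a,\xi_b)-\sum_{a<b,\ c<e}\Gamma^{ab,ce}\,\mathrm{Rm}(\xi_a,\xi_b,\xi_c,\xi_e).$$
Here $\Gamma^{ab,ce}$ are the entries of $\det\Gamma\cdot\Lambda^2(\Gamma^{-1})$. By Jacobi's identity they are signed minors of $\Gamma$, hence polynomials in its entries. By continuity the inequality holds for dependent vectors too.

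Take $\xi_a=\nabla f_a$. The Ricci identity gives
$$\mathrm{Rm}(\xi_a,\xi_b,\xi_c,\xi_e)=\pm\big(\nabla^3f_a(\xi_c,\xi_e,\xi_b)-\nabla^3f_a(\xi_e,\xi_c,\xi_b)\big),$$
and $a\le d$ because $a<b$. Multiply by $\varphi$ and integrate the outermost derivative by parts. ∎

We also use the integrated Bochner formula
$$\int\varphi^2\big(|\nabla^2f|^2+\mathrm{Ric}(\nabla f,\nabla f)\big)=\int\big(\varphi^2(\Delta f)^2+2\varphi\Delta f\langle\nabla\varphi,\nabla f\rangle-2\varphi\nabla^2f(\nabla f,\nabla\varphi)\big).\tag{3.1}$$
It shows that bounds on $\nabla f$ and $\Delta f$ give local integral bounds on $|\nabla^2f|^2$ and on $(\mathrm{Ric}+kg)(\nabla f,\nabla f)\ge0$. With Lemma 3.1 and Cauchy–Schwarz we obtain the following.

**Corollary 3.2.** *If $\mathrm{Ric}\ge-1$, $\mathcal C_m\ge\kappa>0$ and $|\nabla f_a|,|\Delta f_a|\le A$ on $B(z,1)$, then $\operatorname{av}_{B(z,1/4)}\det\Gamma\le C_A/\kappa$.*

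*Proof of Theorem C.* Assume $Y$ is not a point. By the splitting theorem [Gi], the limit measure is a product and $Y$ is $\mathrm{RCD}(0,q)$. Integrals on $M_i$ below use normalized volume.

Let $f_0$ be a compactly supported Lipschitz function on $Y$, and regard $f=P_\varepsilon f_0$ as a function on $\mathbb R^d\times Y$. Approximate $f_0$ locally uniformly by uniformly bounded functions on $M_i$, and apply $P_\varepsilon$ to obtain $f_i$. By the Gaussian bounds for derivatives of the heat kernel, $f_i,\Delta f_i,\Delta^2f_i$ and their gradients are uniformly bounded. By (F1) and (F3), $f_i\to f$ and $\Delta f_i\to\Delta f$ strongly in $H^{1,2}_{\rm loc}$.

Let $\varphi=\chi(z)\varphi_0(y)$, where both factors are nonnegative, Lipschitz and compactly supported, and $\int\chi=1$. Take $\varphi_i$ from (F3) and $u_i$ from (F4). Then $\langle\nabla u_i^a,\nabla f_i\rangle\to0$ in $L^1_{\rm loc}$.

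*The Ricci term.* Apply Lemma 3.1 to $(u_i^1,\dots,u_i^d,f_i)$. We may replace $\mathrm{Ric}$ by $\mathrm{Ric}+k_ig\ge0$ at a cost $o(1)$.

By (3.1), $|\nabla^2f_i|^2$ and $(\mathrm{Ric}+k_ig)(\nabla f_i,\nabla f_i)$ are bounded in $L^1_{\rm loc}$. The same quantities for $u_i^a$ tend to zero in $L^1_{\rm loc}$. Hence the error term tends to zero, as do all the Ricci terms with $(a,b)\ne(m,m)$.

Moreover $0\le\Gamma^{mm}\le\prod_a|\nabla u^a_i|^2\le1+o(1)$, and $\det\Gamma-|\nabla f_i|^2\to0$ in $L^1_{\rm loc}$. Therefore
$$\liminf\int\varphi_i\,\mathrm{Ric}(\nabla f_i,\nabla f_i)\ge\kappa\int\varphi|\nabla f|^2 .$$

*The Hessian term.* Put $\Pi=\sum_adu_i^a\otimes du_i^a$ and $w=\Delta f_i/q$. Then
$$|\nabla^2f_i|^2\ge2w\langle\nabla^2f_i,g-\Pi\rangle-w^2|g-\Pi|^2,$$
and $|g-\Pi|^2\to q$ in $L^1_{\rm loc}$. Since $u_i$ is harmonic,
$$\langle\nabla^2f_i,\Pi\rangle=\sum_a\Big(\operatorname{div}\big(\langle\nabla u_i^a,\nabla f_i\rangle\nabla u_i^a\big)-\nabla^2u_i^a(\nabla u_i^a,\nabla f_i)\Big).$$
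The integral of this against the equi-Lipschitz functions $\varphi_iw$ tends to zero. Thus $\liminf\int\varphi_i|\nabla^2f_i|^2\ge\frac1q\int\varphi(\Delta f)^2$.

*Passing to the limit.* The functions $|\nabla f_i|^2$ are bounded in $H^{1,2}_{\rm loc}$, so they converge weakly there to $|\nabla f|^2$. Pass to the limit in Bochner's formula and integrate out $z$. On $Y$ this gives
$$-\frac12\int\langle\nabla\varphi_0,\nabla|\nabla f|^2\rangle-\int\varphi_0\langle\nabla f,\nabla\Delta f\rangle\ge\int\varphi_0\Big(\kappa|\nabla f|^2+\frac{(\Delta f)^2}q\Big).$$
Since $Y$ is RCD, $|\nabla f|^2\in H^{1,2}(Y)$. So the inequality extends to all $\varphi_0\ge0$ in $H^{1,2}(Y)$.

When $\varphi_0$ and $\Delta\varphi_0$ are bounded, the first term equals $\frac12\int\Delta\varphi_0|\nabla f|^2$. In this form the inequality extends to all $f_0\in L^2$. Letting $\varepsilon\to0$, it holds for every $f$ in the domain of $\Delta$ with $\Delta f\in H^{1,2}$. This is the Bakry–Émery condition $\mathrm{BE}(\kappa,q)$, so $Y$ is $\mathrm{RCD}(\kappa,q)$ [EKS, CM]. The diameter bound is the Bonnet–Myers theorem for such spaces. ∎

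## 4. Flat blow-downs and Theorem D

Call $(M_i,x_i,r_i)$ *admissible* if $\mathcal C_m\ge q-1$, $\mathrm{Ric}\ge-k_i$, $r_i\to\infty$ and $k_ir_i^2\to0$. To *rescale by $r$* means to divide distances by $r$, times by $r^2$, and the measure by $r^d$. This preserves $\mathcal N$.

An admissible sequence is *flat of density $\theta>0$* if its rescalings by $r_i$ converge to $(\mathbb R^d,\theta\,dz)$. On that space $\mathcal N\equiv\log\theta$.

**Proposition 4.1.** *The density of a flat sequence is at most $|S^q|$.*

*Proof.* We use a maximal function argument as in [KW]. By (F4) there are harmonic maps $u_i$ on $B(x_i,4r_i)$ with $|\nabla u_i^a|\le1+o(1)$ such that $u_i/r_i$ converges to the identity of $\mathbb R^d$. Moreover
$$e_i=\sum_{a,b}\big(|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta_{ab}|+r_i^2|\nabla^2u_i^a|^2\big)$$
has average at most $\varepsilon_i^2$, where $\varepsilon_i\to0$. Let $E_i$ be the set of $y\in B(x_i,r_i)$ with $\operatorname{av}_{B(y,r)}e_i\le\varepsilon_i$ for all $r\le r_i$. The maximal inequality gives $\operatorname{vol}E_i=(\theta+o(1))\omega_dr_i^d$.

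Suppose $y_i\in E_i$ and $1\le\ell_i=o(r_i)$. By (F4), a subsequence of $(M_i,\ell_i^{-2}g_i,y_i)$ converges to some $\mathbb R^d\times Y$, and $(u_i-u_i(y_i))/\ell_i$ converges to the projection. By Theorem C, $Y$ is a point if $\ell_i\to\infty$.

Choose a unit lattice cube $Q_i\subset\mathbb R^d$ maximizing the volume of $A_i=E_i\cap u_i^{-1}(Q_i)$. Since $u_i/r_i$ converges to the identity, $\operatorname{diam}A_i=o(r_i)$. In fact $\operatorname{diam}A_i$ is bounded. Otherwise take $\ell_i=\operatorname{diam}A_i\to\infty$ along a subsequence. The limit then contains two points at distance one with the same projection, although $Y$ is a point.

Now take $\ell_i=1$ and $y_i\in A_i$. Along a subsequence, the unnormalized volumes converge either to zero or to $dz\otimes\mathcal H^q$ [CC2, DG]. In the second case $(Y,\mathcal H^q)$ is $\mathrm{RCD}(q-1,q)$ by Theorem C, so Bishop's inequality [DG] gives $\mathcal H^q(Y)\le|S^q|$. The sets $A_i$ accumulate in the product of a closed unit cube with $Y$. In both cases, therefore, $\limsup\operatorname{vol}A_i\le|S^q|$.

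At most $(1+o(1))\omega_dr_i^d$ lattice cubes meet $u_i(E_i)$. Hence $\theta\le|S^q|$. ∎

**Proposition 4.2.** *Let $(M_i,x_i,r_i)$ be admissible with $\mathcal N(x_i,r_i^2)\to\ell\in\mathbb R$. After passing to a subsequence and changing the points and scales, one obtains a flat sequence of density at least $e^\ell$.*

*Proof.* By (2.5), a subsequence of the rescalings converges to a space $(X,\mu,x)$. By (1.1), $\mu(B(y,r))\le Cr^d$ for all $y,r$, and so $\mathcal N_X\le C$.

By (2.4), $(\partial_t-\Delta)\mathcal N\le Ck_i+q\lambda_t/2t$. Fix $s\in(0,1)$. Since $\mathcal N$ is bounded above, the maximum principle gives
$$\mathcal N(x_i,r_i^2)\le P_{(1-s)r_i^2}\mathcal N(\cdot,sr_i^2)(x_i)+Ck_ir_i^2+\frac q2\int_s^1P_{(1-t)r_i^2}\lambda_{tr_i^2}(x_i)\,\frac{dt}t .$$
The last integrand is bounded. For each $t<1$ it tends to zero by (2.4), using the semigroup property if $t\le\frac12$ and the parabolic Harnack inequality otherwise. Hence
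$$\ell\le\int K_X(x,y,1-s)\,\mathcal N_X(y,s)\,d\mu(y).$$
Let $s\to0$. By Fatou's lemma there are a point $y$ as in (F2) and times $s_j\to0$ with $\lim\mathcal N_X(y,s_j)\ge\ell$.

By (2.5), a subsequence of the rescalings of $(X,\mu,y)$ by $\sqrt{s_j}$ converges to $(\mathbb R^l,\theta\,dz)$ for some $l$ and $\theta>0$. The bound $\theta\omega_lr^l\le Cr^d$ holds for all $r>0$, so $l=d$. By (F1), $\log\theta\ge\ell$. A diagonal argument gives the flat sequence. ∎

*Proof of Theorem D.* If it failed, there would be an admissible sequence with $\lim\mathcal N(x_i,r_i^2)>\log|S^q|$. The limit is finite by (1.1) and (2.5). This contradicts Propositions 4.1 and 4.2. ∎

## 5. Proof of Theorem A

Let $v$ be the upper limit in Theorem A, and assume $v>0$. Choose $R_i\to\infty$ realizing $v$, such that the rescalings of $(M,o)$ by $R_i$ converge. By Bishop–Gromov, $V(x,R_i)/\omega_dR_i^d\to v$ for every fixed $x$. In this section $R$ runs through the sequence $R_i$.

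Define $\theta$ by
$$\log\theta=\limsup_{t\to\infty}\ \sup_{y\in M}\mathcal N(y,t).$$
By (2.5) and Theorem D, $0<\theta\le|S^q|$. Proposition 4.2 gives a flat sequence $(M,x_j,r_j)$ of density at least $\theta$, and by (F1) its density equals $\theta$. **We prove that $v\le\theta$.**

The motivation is as follows. On a smooth weighted $d$-manifold with nonnegative Bakry–Émery curvature and density at most $\theta$, the comparison argument of Wei–Wylie [WW] gives $V(x,R)\le\omega_dR^d\,\theta^2/\theta(x)$, where $\theta(x)$ is the density at $x$. We prove an entropy version of this inequality directly on $M$ and apply it at $x_j$.

### 5.1 The Fisher metric is close to a slowly varying tensor

**Lemma 5.1.** *For bounded smooth $\psi$ with $\psi,\Delta\psi\in L^2$,*
$$\int(g-G_s)(\nabla\psi,\nabla\psi)\le2s\int(\Delta\psi)^2 .$$

*Proof.* Put $\mathrm{Var}=P_s(\psi^2)-(P_s\psi)^2$. Since $\int d_xK\,dy=0$, Cauchy–Schwarz gives the Cramér–Rao inequality $\langle\nabla P_s\psi,\xi\rangle^2\le\mathrm{Var}\cdot G_s(\xi,\xi)/2s$. Hence
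$$2\langle\nabla P_s\psi,\nabla\psi\rangle\le G_s(\nabla\psi,\nabla\psi)+\mathrm{Var}/2s .$$
By the spectral theorem, $\int\mathrm{Var}\le2s\|\nabla\psi\|_2^2$ and $\int\langle\nabla P_s\psi,\nabla\psi\rangle\ge\|\nabla\psi\|_2^2-s\|\Delta\psi\|_2^2$. Integrating the displayed inequality proves the lemma. ∎

By (2.4), $|G_s|^2\le d+q\lambda_s$. Integrating the bound on $P_s\lambda_s$ over $B(o,5R)$ and using (2.1) gives
$$\operatorname{av}_{B(o,4R)}\lambda_s\le Cs^{-1/m}\qquad(s\le R^2).\tag{5.1}$$

**Lemma 5.2.** *For each small $\eta>0$ there is $A_\eta$ such that, for all large $R$, there is a smooth symmetric tensor $\Pi$, compactly supported in $B(o,4R)$, with $|\Pi|\le C$ and*
$$\operatorname{av}_{B(o,4R)}|\operatorname{div}\Pi|^2\le\frac{A_\eta}{R^2},\qquad\operatorname{av}_{B(o,4R)}|G_s-\Pi|^2\le C(\eta+s^{-1/m})\quad(1\le s\le R).$$

*Proof.* Let $(X,\mu)$ be the limit of the rescalings. At a point $y$ as in (F2) with tangent cone $\mathbb R^l$, we have $\mu(B(y,2r))/\mu(B(y,r))\to2^l$ as $r\to0$. Since $\mu(B(y,r))\le Cr^d$, it follows that $l\ge d$.

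Apply Vitali's theorem on $X$, and then (F4). For large $R$ we get finitely many disjoint balls $B_\nu\subset B(o,4R)$ covering all but a fraction $\eta$ of its volume. Their radii are $\varrho_\nu R$, with $\varrho_\nu$ independent of $R$. Each doubled ball carries a harmonic map $u_\nu$ to $\mathbb R^d$, vanishing at the centre, with $|\nabla u_\nu^a|\le2$ and
$$\operatorname{av}_{B_\nu}\sum_{a,b}\big(|\langle\nabla u_\nu^a,\nabla u_\nu^b\rangle-\delta_{ab}|+(\varrho_\nu R)^2|\nabla^2u_\nu^a|^2\big)\le\eta .$$
Let $\chi_\nu$ be a cutoff supported in $B_\nu$, equal to one on $(1-\eta)B_\nu$, with $|\nabla\chi_\nu|\le C/(\eta\varrho_\nu R)$. Put
$$\Pi=\sum_{\nu,a}\chi_\nu\,du_\nu^a\otimes du_\nu^a .$$
The bounds on $|\Pi|$ and $\operatorname{div}\Pi$ follow directly. Next,
$$|G_s-\Pi|^2\le q\lambda_s+\big(d+|\Pi|^2-2\operatorname{tr}\Pi\big)+2\langle g-G_s,\Pi\rangle .$$
The first term is controlled by (5.1), and the second has average at most $C\eta$. For the third, apply Lemma 5.1 to $u_\nu^a$ times a cutoff that equals one on $B_\nu$ and is supported in $2B_\nu$. Since $g-G_s\ge0$, the average is at most $Cs\max_\nu(\varrho_\nu R)^{-2}$. This tends to zero uniformly for $s\le R$. ∎

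### 5.2 Brownian bridges

Fix $x\in M$. For $y\in M$ and $0<t<U$, put $\tau=U-t$, $\sigma=t\tau/U$, and
$$a=\log K(x,\cdot,t),\qquad b=\log K(\cdot,y,\tau),\qquad\pi=\pi_t^{y,U}=\frac{e^{a+b}}{K(x,y,U)} .$$
Then $\pi$ is the time-$t$ density of the Brownian bridge from $x$ to $y$ of duration $U$. Define
$$\alpha=-\int\pi\Delta a,\qquad\beta=-\int\pi\Delta b,\qquad\Phi=-\int\pi\log\pi .$$
The following formulas are familiar from the theory of entropic interpolation [L].

**Lemma 5.3.** *These functions are locally absolutely continuous in $t$, and*
$$\alpha+\beta=\int\pi|\nabla\log\pi|^2,\qquad\alpha\le\frac n{2t},\qquad\beta\le\frac n{2\tau},\qquad|\alpha|,|\beta|\le\frac n{2\sigma},\tag{5.2}$$
$$\Phi'=\alpha-\beta,\qquad\alpha'\le-2\int\pi|\nabla^2a|^2,\qquad\beta'\ge2\int\pi|\nabla^2b|^2 .\tag{5.3}$$

*Proof.* The density $\pi$ has Gaussian decay, $\nabla a$ and $\nabla b$ grow at most linearly, and $\Delta a$ and $\Delta b$ are bounded below. So cutoffs can be removed in the integrations by parts that follow.

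We have $\alpha=\int\pi\langle\nabla a,\nabla(a+b)\rangle$, and similarly for $\beta$. Together with (2.2) and $1/\sigma=1/t+1/\tau$, this gives (5.2). The equation $\partial_t\pi=\operatorname{div}(\pi\nabla(a-b))$ gives $\Phi'=\alpha-\beta$.

The term $\int\pi\langle\nabla a,\nabla b\rangle=-\partial_U\log K(x,y,U)$ is independent of $t$. Bochner's formula gives
$$(\partial_t-\Delta)(e^a|\nabla a|^2)=-2e^a\big(|\nabla^2a|^2+\mathrm{Ric}(\nabla a,\nabla a)\big).$$
The right side has a sign, so we may integrate against the backward solution $e^b$ and remove the cutoff. This proves the assertion about $\alpha$. The argument for $\beta$ is symmetric. ∎

Fix $c>0$ and set $T=R/c$. Let $(X_t)_{0\le t\le T}$ be the bridge from $x$ to a uniformly distributed point of $B(x,R)$. It is a Markov process with densities
$$\rho_t=K(x,\cdot,t)\,h_t,\qquad h_t=\operatorname{av}_{y\in B(x,R)}\frac{K(\cdot,y,T-t)}{K(x,y,T)} .$$
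Given $X_U=y$, the variable $X_t$ has density $\pi^{y,U}_t$ for $t<U\le T$. Write $H$ for entropy relative to volume.

**From now on, $\alpha,\beta,\Phi$ are averaged over $y$ with density $\rho_U$.** Formulas (5.2) and (5.3) persist after averaging. Now $\Phi(t)=H(X_t\mid X_U)$, and $\alpha(t)=-\int\rho_t\Delta a$ does not depend on $U$.

The equation $\partial_t\rho=2\operatorname{div}(\rho\nabla a)-\Delta\rho$ gives
$$\frac d{dt}H(X_t)=2\alpha-\int\frac{|\nabla\rho_t|^2}{\rho_t}\le2\alpha,\qquad\frac d{dt}\int\rho_ta=-\int\rho_t|\nabla a|^2 .\tag{5.4}$$
For large $R$ we also have
$$\rho_t\le\frac{(T/t)^n}{V(x,R)}\ \text{ on }M,\qquad\rho_t\le Ce^{-cR/3}K(x,\cdot,t)\ \text{ outside }B(x,3R).\tag{5.5}$$

To prove the first bound, put $w=(T/t)^ne^{-a}/V(x,R)$. By (2.2), $(\partial_t+\Delta)w=-(n/t+2\Delta a)w\le0$. Thus $w$ is a positive backward supersolution. At time $T$ it dominates $h_T=1_{B(x,R)}e^{-a}/V(x,R)$, so $w\ge P_{T-t}h_T=h_t$.

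For the second bound, let $|xy|\le R$ and $|xz|\ge3R$. Then (2.1) and Bishop–Gromov give
$$\frac{K(z,y,T-t)}{K(x,y,T)}\le C\Big(\frac T{T-t}\Big)^{n/2}\exp\Big(\frac{R^2}{3T}-\frac{4R^2}{5(T-t)}\Big).$$
Since $R^2/T=cR$ is large, this is at most $Ce^{-cR/3}$.

### 5.3 The comparison inequality

Fix $t_1>0$, $\delta\in(0,\frac14)$ and $s\ge2$, and assume $cs\le1$. Let $\mathcal E$ denote any quantity of the form
$$\mathcal E=C\delta\log(1/\delta)+C_\delta\big(s^{-1/(4m)}+cs\big)+o(1).$$
Here $o(1)\to0$ as $R\to\infty$ with $x,c,t_1,\delta,s$ fixed, and $C_\delta$ depends only on $n$ and $\delta$.

**Proposition 5.4.** *Put $\mathcal N_*=\sup_y\mathcal N(y,s^2)$ and $H_*=H(X_{t_1}\mid X_{\delta T})$. Then*
$$\log V(x,R)\le H(X_{t_1})-2H_*+2\mathcal N_*+d\log(4\pi eT)+\mathcal E .$$

*Proof.* Let $U\in[\delta T,(1-\delta)T]$. All estimates below are uniform in $U$. Let $\mathcal Q_U(t)$ be the average over $y$ of $\int\pi(|\nabla^2a|^2+|\nabla^2b|^2)$.

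**Step 1: a $d$-dimensional differential inequality.** Let $\delta U\le t\le U-s$. Put $G=G_{\sqrt\tau}$ and $f=\log\pi$. Pointwise,
$$t|\nabla^2a|^2+\tau|\nabla^2b|^2\ \ge\ \sigma|\nabla^2f|^2\ \ge\ -\langle\nabla^2f,G\rangle-\frac{|G|^2}{4\sigma}\ \ge\ G(\nabla f,\nabla f)-\frac{\langle\nabla^2\pi,G\rangle}\pi-\frac{d+q\lambda_{\sqrt\tau}}{4\sigma}.$$
Lemma 5.1 for $\psi=\sqrt\pi$, together with (2.6), gives
$$\int\pi\,G(\nabla f,\nabla f)\ge\int\pi|\nabla f|^2-C\sqrt\tau\int\pi|\nabla^2f|^2 .$$
Integrate the pointwise inequality against $\pi$ and average over $y$. The average of $\pi$ is $\rho_t$. By Lemma 5.3, for almost every $t$,
$$-t\alpha'+\tau\beta'\ge2(\alpha+\beta)-\frac d{2\sigma}-e(t),$$
where
$$e(t)=C\sqrt\tau\,\mathcal Q_U+\frac C\sigma\int\rho_t\lambda_{\sqrt\tau}+2\Big|\int\langle\nabla^2\rho_t,G\rangle\Big| .$$
Multiply by $t/U\le1$ and use $\sigma'=1-2t/U$. This gives
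$$\beta\le\frac d{2\tau}+\Big(\sigma\beta-\frac{t^2}U\alpha\Big)'+e .\tag{5.6}$$

**Step 2: $\int_{\delta U}^{U-s}e\,dt\le\mathcal E$.** By Lemma 5.3, the integral of $\mathcal Q_U$ over $\{t\ge\delta U,\ \tau_0\le\tau\le2\tau_0\}$ is at most $C_\delta/\tau_0$. Summing dyadically, the first term of $e$ contributes at most $C_\delta s^{-1/2}$.

For $t\ge\delta^2T$ and bounded $F\ge0$, (5.5) gives
$$\int\rho_tF\le C_\delta\operatorname{av}_{B(o,4R)}F+Ce^{-cR/3}\sup F .\tag{5.7}$$
So by (5.1) the second term contributes at most $C_\delta s^{-1/(2m)}+o(1)$.

For the third term, write $\rho_t$ as the average of the densities $\pi^{y,T}_t$. On $I=[\delta^2T,(1-\delta)T]$, Cauchy–Schwarz, (2.6) and Lemma 5.3 give
$$\int\frac{|\nabla\rho_t|^2}{\rho_t}\le\frac{C_\delta}T,\qquad\int_I\int\frac{|\nabla^2\rho_t|^2}{\rho_t}\,dt\le C\int_I\mathcal Q_T\,dt\le\frac{C_\delta}T .$$
Take $\Pi$ from Lemma 5.2, and write
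$$\int\langle\nabla^2\rho_t,G\rangle=\int\langle\nabla^2\rho_t,G-\Pi\rangle-\int\langle\nabla\rho_t,\operatorname{div}\Pi\rangle .$$
Note that $\sqrt s\le\sqrt\tau\le R$ for large $R$. By Cauchy–Schwarz, (5.5) and (5.7), the time integral of the absolute value is at most
$$C_\delta\big(\eta+s^{-1/(2m)}+o(1)\big)^{1/2}+C_\delta\sqrt{A_\eta T}/R .$$
Now $\sqrt T/R\to0$, and $\eta$ is arbitrary. This proves Step 2.

**Step 3: integrating (5.6).** Let $\tau\in[s,s^2]$. Integrate (5.6) from $t_*=\delta U$ to $U-\tau$. Since $\beta$ is nondecreasing, we may add the inequality $\int_{t_1}^{t_*}\beta\le(t_*-t_1)\beta(t_*)$. For large $R$, the terms at $t_*$ sum to
$$(\delta t_*-t_1)\beta(t_*)+\delta t_*\alpha(t_*)\le n\delta .$$
At the upper endpoint we use $\alpha(U-\tau)\ge\alpha(U)$. We also use $|\alpha|\le C_\delta/T$ on $I$, which is (5.2) for duration $T$. We obtain
$$Z(\tau):=\int_{t_1}^{U-\tau}\beta\,dt+\frac d2\log\tau\ \le\ \frac d2\log U+\tau\beta(U-\tau)-U\alpha(U)+\mathcal E .$$
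Since $\tau\beta(U-\tau)=\frac d2-\tau Z'(\tau)$, this says
$$(\tau Z)'\le\frac d2(\log U+1)-U\alpha(U)+\mathcal E .$$
By (5.2), $|\tau Z'|\le2n$. So the average of $(\tau Z)'$ over $[s,s^2]$ differs from $Z(s^2)$ by at most $2n\log s/(s-1)$. Therefore
$$\int_{t_1}^{U-s^2}\beta\,dt\le\frac d2\Big(\log\frac U{s^2}+1\Big)-U\alpha(U)+\mathcal E .\tag{5.8}$$

**Step 4: the entropy near the endpoint.** Let $\pi=\pi^{y,U}_{U-s^2}$, $\nu=K(y,\cdot,s^2)$ and $D(y)=\int\pi\log(\pi/\nu)\ge0$. We have $\log(\pi/\nu)=a(\cdot,U-s^2)-a(y,U)$. Hence (5.4), (2.3) and (5.5) give
$$\int\rho_UD=\int_{U-s^2}^U\int\rho_t|\nabla a|^2\,dt\le C_\delta c^2s^2+o(1).$$
The function $F=-\log\nu-S(y,s^2)$ has $\nu$-mean zero and satisfies $|F(z)|\le C(1+|yz|^2/s^2)$. By (2.1), $\log\int\nu e^{\gamma F}\le C\gamma^2$ for $0<\gamma\le\gamma_0(n)$. Jensen's inequality then gives $\int\pi F\le D/\gamma+C\gamma$.

Now $-\int\pi\log\pi=S(y,s^2)+\int\pi F-D$. Take $\gamma=\gamma_0cs$ and average over $y$ to get
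$$\Phi(U-s^2)\le\mathcal N_*+\frac d2\log(4\pi es^2)+\mathcal E .\tag{5.9}$$

**Step 5: integration in $U$.** By the Markov property, $\Phi(t_1)=H(X_{t_1}\mid X_U)\ge H_*$. Also $\int_{U-s^2}^U\alpha=o(1)$. Combine $\alpha=\Phi'+\beta$ with (5.8) and (5.9):
$$\int_{t_1}^U\alpha\,dt+U\alpha(U)\le\mathcal N_*-H_*+\frac d2\log(4\pi eU)+\frac d2+\mathcal E .$$
Since $\alpha$ does not depend on $U$, this says $(UW)'\le\mathcal E$, where
$$W(U)=\int_{t_1}^U\alpha\,dt-\frac d2\log(4\pi eU)-\mathcal N_*+H_* .$$
Put $U_0=\delta T$ and $U_1=(1-\delta)T$. By (5.2) for duration $T$, $|W(U_1)-W(U_0)|\le C\log(1/\delta)$. Integrating over $[U_0,U_1]$ gives
$$W(U_1)\le\mathcal E+\frac{U_0}{U_1-U_0}\big(W(U_0)-W(U_1)\big)\le\mathcal E .$$
Finally, (5.5) and (5.4) give
$$\log V(x,R)+n\log(1-\delta)\le H(X_{U_1})\le H(X_{t_1})+2\int_{t_1}^{U_1}\alpha\,dt .$$
The last two displays prove the proposition. ∎

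### 5.4 Choosing the starting point

**Lemma 5.5.** *For every $\varepsilon>0$ there is $L$ with the following property. Take $x=x_j$, $t_1=r_j^2$ and $c=L/r_j$. For all large $j$, and then for all large $R$,*
$$H(X_{t_1})\le\log\big(\theta\omega_d(ct_1)^d\big)+\varepsilon,\qquad H_*\ge\log\theta+\frac d2\log(4\pi et_1)-\varepsilon .$$

*Proof.* For $y\in B(x,R)$ put $\Lambda=\log\big(\sup K(\cdot,y,1)/K(\cdot,y,T)\big)$. By (2.1), $\sup K(\cdot,y,1)\le CK(y,y,1)$. So (2.2) gives
$$\Lambda(x)\le\frac{R^2}{4(T-1)}+C\log T .$$
By (2.3), $\sqrt\Lambda$ is Lipschitz with constant $1/(2\sqrt{T-1})$. Put $c'=(L+1)/r_j>c$. For large $R$ and all $z'$,
$$\log\frac{K(z',y,T)}{K(x,y,T)}=\Lambda(x)-\Lambda(z')\le|xz'|\sqrt{\frac{\Lambda(x)}{T-1}}\le\frac{c'}2|xz'| .$$
Apply the Harnack inequality (2.2), with $z'$ on a minimizing geodesic from $z$ to $x$ and $|zz'|=\min\{|xz|,c't\}$. For $t\le Lt_1$ and large $R$ this gives
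$$\rho_t(z)\le2K(x,z,t)\exp\frac{|xz|^2-(|xz|-c't)_+^2}{4t}\le2K(x,z,t)e^{c'|xz|/2}.\tag{5.10}$$

Rescale by $r_j$, so that $t_1=1$ and $c'=L+1$. All entropies decrease by $d\log r_j$, and the spaces converge to $(\mathbb R^d,\theta\,dz)$. By (5.10), $\rho_1$ and $\rho_L$ have uniform Gaussian tails.

For the first estimate, put $F(z)=(|xz|-L-\sqrt L)_+$. Jensen's inequality gives $H(X_1)\le\int\rho_1F+\log\int e^{-F}$. By (5.10) and (F1), the upper limit of the right side as $j\to\infty$ is at most
$$2(4\pi)^{-d/2}\int_{\mathbb R^d}F\,e^{-(|z|-L-1)_+^2/4}\,dz+\log\Big(\theta\int_{\mathbb R^d}e^{-F}dz\Big).$$
For large $L$ this is at most $\log(\theta\omega_dL^d)+\varepsilon/2$.

For the second estimate, the Markov property gives $H_*\ge H(X_1\mid X_L)$ for large $R$. By (F1), the entropy of $\pi_1^{y,L}$ converges, uniformly for bounded $|xy|$, to the Euclidean value
$$\log\theta+\frac d2\log\big(4\pi e(1-1/L)\big).$$
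By (2.1), that entropy is at least $-C_{L,\theta}(1+|xy|^2)$ for every $y$. Average against $\rho_L$ and take $L$ large. ∎

We can now finish the proof. Given $\varepsilon>0$, choose the parameters in this order:

1. $\delta$ small, so that $C\delta\log(1/\delta)\le\varepsilon$.
2. $s$ large, so that $C_\delta s^{-1/(4m)}\le\varepsilon$ and $\mathcal N_*\le\log\theta+\varepsilon$.
3. $L$ and then $j$ as in Lemma 5.5, with $j$ so large that $cs\le1$ and $C_\delta cs\le\varepsilon$.

Proposition 5.4 and Lemma 5.5 give, as $R\to\infty$,
$$\log V(x_j,R)\le\log\big(\theta\omega_d(ct_1)^d\big)+d\log\frac T{t_1}+8\varepsilon+o(1)=\log(\theta\omega_dR^d)+8\varepsilon+o(1).$$
Hence $v\le\theta\le|S^q|$. This proves Theorem A. ∎

## 6. Proof of Theorem B

By (1.1) and scaling, we may assume $k=1$ and $R\ge1$. Fix a large number $c\ge c_0(n)$. In this section $A$ denotes constants depending only on $n$ and $c$. It suffices to prove that, for $\kappa\ge\kappa_0(n,c)$,
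$$V(x,R)\le A\kappa^{-q/2}R\exp\big((\sqrt{d-1}+C/c)R\big).\tag{6.1}$$

**Step 1: Green kernels.** By Bishop–Gromov, choose $C_1(n)\ge n$ such that $\sum_je^{-C_1|zy_j|/2}\le C$ for every $z$ and every $1$-separated set $\{y_j\}$. Put $\mathsf G(z,y)=\int_0^\infty e^{-c^2t}K(z,y,t)\,dt$. For $|zy|\ge1$,
$$A^{-1}e^{-(c+C)|zy|}\le V(y,1)\,\mathsf G(z,y)\le Ae^{-C_1|zy|},\qquad|\nabla_z\log\mathsf G|\le A .\tag{6.2}$$
The upper bound, and the lower bound at $|zy|=1$, follow from (2.1). The lower bound extends by the maximum principle, because Laplacian comparison makes $e^{-(c+C)|zy|}$ a subsolution of $\Delta-c^2$ on $\{|zy|\ge1\}$. The gradient bound is the local Li–Yau estimate applied to $e^{c^2t}\mathsf G$.

Take a maximal $20$-separated subset of $B(x,R)$ containing $y_0=x$. By (6.2), its other points fall into at most $AR$ classes, in each of which $V(y,1)\mathsf G(x,y)$ lies in one interval $[\gamma,2\gamma]$. Let $y_1,\dots,y_N$ be a largest class. By (1.1),
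$$V(x,R)\le A\kappa^{-q/2}(1+RN).\tag{6.3}$$
So we may assume $N\ge1$. Note that $-\log\gamma\le(c+C)R+A$.

Define
$$e^a=\mathsf G(x,\cdot),\qquad e^{b_j}=\frac{\mathsf G(\cdot,y_j)}{N\mathsf G(x,y_j)},\qquad e^b=\sum_{j=1}^Ne^{b_j},\qquad p_j=e^{b_j-b},\qquad\rho=e^{a+b}.$$
Away from the poles, each $f\in\{a,b,b_j\}$ satisfies $\Delta f+|\nabla f|^2=c^2$. Write $\mathbb E$ for averaging over $j$ with weights $p_j$, so that $\nabla b=\mathbb E\nabla b_j$. Put
$$\zeta_j=\nabla b_j-\nabla b,\qquad J=\mathbb E\,\zeta_j\otimes\zeta_j=\nabla^2b-\mathbb E\nabla^2b_j,\qquad\mathsf H=-\sum_jp_j\log p_j .$$
At $x$ we have $b=0$ and $\mathsf H=\log N$.

Let $\mathcal A_j=B(y_j,4)\setminus B(y_j,1)$. For $j\ge1$ and $z\in\mathcal A_j$, (6.2) gives
$$|b+\log(N\gamma)|\le A,\qquad p_l\le Ae^{-C_1|zy_l|},\qquad e^a\le\frac{A\gamma}{V(y_j,1)} .$$
Thus $\mathsf H\le\sum_l\sqrt{p_l}\le A$ on $\mathcal A_j$, and $\int_{\mathcal A_j}\rho\le A/N$. On $B(x,4)$ we have $|b|\le A$, and $\int e^a=c^{-2}$. Therefore
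$$\int_{B(x,4)}\rho+\sum_{j\ge1}\int_{\mathcal A_j}\rho\le A .\tag{6.4}$$

**Step 2: integral estimates.** Let $\eta$ be a cutoff that vanishes on $\bigcup_{j\ge0}B(y_j,3)$, equals one outside $\bigcup_{j\ge0}B(y_j,4)$, and satisfies $|\nabla\eta|+|\Delta\eta|\le C$. Let $\eta_1$ agree with $\eta$, except that $\eta_1=1$ on $B(x,4)$. Write $[F]=\int\eta\rho F$. By (6.2), the integrations by parts below produce no terms at infinity.

Put $\mathcal LF=e^{-b}(\Delta-c^2)(e^bF)=\Delta F+2\langle\nabla b,\nabla F\rangle$. Green's identity gives
$$\int\eta_1\rho\,\mathcal LF=-F(x)+\int\rho F\big(\Delta\eta_1+2\langle\nabla\eta_1,\nabla a\rangle\big).$$
Since $\mathcal Lp_j=0$, we have $\mathcal L\mathsf H=-\operatorname{tr}J$. Also $\mathcal Lb=c^2+|\nabla b|^2=2c^2-\Delta b$. Both are bounded by $A$ on $B(x,4)$. Take $F=\mathsf H$ and then $F=b+\log(N\gamma)$, and use (6.4). This gives
$$\log N\le[\operatorname{tr}J]+A,\qquad[2c^2-\Delta b]\le(c+C)R+A .\tag{6.5}$$

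For $f\in\{a,b,b_j\}$, we have $|\nabla f|^2=c^2-\Delta f\le c^2+Cc+|\nabla^2f|^2/c$. So Bochner's formula gives
$$\tfrac12(\Delta-c^2)(e^f|\nabla f|^2)\ge e^f\big(|\nabla^2f|^2-|\nabla f|^2\big)\ge e^f\big((1-1/c)|\nabla^2f|^2-c^2-Cc\big).$$
Integrate against $\eta e^b$ if $f=a$, and against $\eta e^a$ otherwise, summing over $j$ when $f=b_j$. By (6.4), the left sides are at most $A$. Put $\mathcal T=[1]+A_0$, with $A_0(n,c)$ sufficiently large. Then
$$[|\nabla^2a|^2],\quad[|\nabla^2b|^2],\quad[\mathbb E|\nabla^2b_j|^2]\ \le\ (c+C)^2\mathcal T .\tag{6.6}$$
In particular $[\Delta b]\le Cc\mathcal T$. From (6.5), (6.6) and Cauchy–Schwarz,
$$\mathcal T\le\Big(1+\frac Cc\Big)\frac R{2c}+A,\qquad[|J|^2]\le4(c+C)^2\mathcal T,\qquad[|J|]\le2(c+C)\mathcal T .\tag{6.7}$$

Next apply (2.6) to $f=a+b_j$ and sum over $j$. Since $\zeta_j=\nabla(a+b_j)-\mathbb E\nabla(a+b_l)$, we get $[\mathbb E|\zeta_j|^4]\le Cc^2\mathcal T$. Subtracting the equations for $b$ and $b_j$ gives
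$$2\langle\nabla b,\zeta_j\rangle=\Delta b-\Delta b_j-|\zeta_j|^2 .$$
Squaring and averaging, we obtain
$$[J(\nabla b,\nabla b)]\le Cc^2\mathcal T .\tag{6.8}$$

**Step 3: $J$ almost has rank at most $d-1$.** Let $\mu$ be the $m$-th largest eigenvalue of
$$\mathsf M=\mathbb E\,db_j\otimes db_j=J+db\otimes db .$$
By Cauchy–Binet,
$$\mu^m\le\sum_{j_1,\dots,j_m}p_{j_1}\cdots p_{j_m}\,|db_{j_1}\wedge\dots\wedge db_{j_m}|^2 .$$
If $z\in\operatorname{supp}\eta$, then on $B(z,1)$ we have $|\nabla b_j|,|\Delta b_j|\le A$, and $p_j$ and $\rho$ vary by a factor at most $A$. Corollary 3.2 gives $\operatorname{av}_{B(z,1/4)}\mu^m\le A/\kappa$. Cover $\operatorname{supp}\eta$ by such balls with bounded overlap and use (6.4). For $\kappa\ge\kappa_0(n,c)$ we get
$$[\mu]\le A\kappa^{-1/m}\mathcal T\le\mathcal T .\tag{6.9}$$

We claim that, pointwise,
$$\operatorname{tr}J\le\sqrt{d-1}\,|J|+2n\mu+\frac C{c^2}\big(J(\nabla b,\nabla b)+(\Delta b)^2+|J|^2\big).\tag{6.10}$$
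If $|\Delta b|+|J|>c^2/2$, the last term alone suffices.

Otherwise $|\nabla b|^2\ge c^2/2+|J|$. Put $\xi=\nabla b/|\nabla b|$. Let $\nu$ be the $d$-th largest eigenvalue of $J|_{\xi^\perp}$, and let $E\subset\xi^\perp$ be a $d$-plane on which $J\ge\nu$. For $w\in E$ and $t\in\mathbb R$,
$$\mathsf M(w+t\xi,w+t\xi)\ge\tfrac12J(w,w)+t^2\big(|\nabla b|^2-J(\xi,\xi)\big)\ge\tfrac\nu2(|w|^2+t^2),$$
where we used $\nu\le|J|\le c^2/2$. Hence $\nu\le2\mu$. The largest $d-1$ eigenvalues of $J|_{\xi^\perp}$ sum to at most $\sqrt{d-1}\,|J|$, and the others are at most $\nu$. Also $J(\xi,\xi)\le2c^{-2}J(\nabla b,\nabla b)$. This proves (6.10).

Combining (6.5)–(6.10),
$$\log N\le(2c\sqrt{d-1}+C)\mathcal T+A\le(\sqrt{d-1}+C/c)R+A .$$
With (6.3), this proves (6.1). Choosing $c\ge C/\varepsilon$ and $\delta=1/\kappa_0$ proves Theorem B. ∎

## 7. Equality in Theorem A is not rigid

**Proposition 7.1.** *If $m\ge4$, then $\mathbb R^d\times S^q$ carries a complete metric with $\mathrm{Ric}>0$, $\mathcal C_m>q-1$, and $V(o,R)/\omega_dR^d\to|S^q|$.*

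*Proof.* We use the warped ansatz familiar from $p$-brane metrics:
$$g=e^{2w}dz^2+e^{-2\gamma w}g_{S^q},\qquad\gamma=\frac{d-2}q>0,\qquad w=\varepsilon\Big(1+\frac{|z|^2}{L^2}\Big)^{-1/4}.$$
All derivatives below are Euclidean. Since $d\ge3$,
$$-\Delta w\ge\frac w{4(L^2+|z|^2)},\qquad|\nabla w|^2\le\frac{\varepsilon w}{4(L^2+|z|^2)},\qquad|\nabla^2w|\le\frac{Cw}{L^2}.$$
The mixed Ricci components vanish. The horizontal part is
$$-\Delta w\,dz^2-(d-2)(1+\gamma)\,dw\otimes dw,$$
which is positive for small $\varepsilon$. The vertical eigenvalue is $(q-1)e^{2\gamma w}+\gamma e^{-2w}\Delta w$, which is positive for large $L$.

At each point, the curvature tensor differs by $O(w/L^2)$ from that of the product of $\mathbb R^d$ with a sphere of radius $e^{-\gamma w}$. So for large $L$,
$$\mathcal C_m\ge(q-1)e^{2\gamma w}-Cw/L^2>q-1 .$$
Finally, $w\to0$ at infinity, so $g$ has the same volume asymptotics as the product metric. ∎
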